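# Exact laws for the wandering of a contact line at equilibrium

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the contact line on a disordered substrate, in the model that Hazareesing and Mézard solved within a variational replica approximation. We prove, with no approximation, that the height correlation function of the infinite line is $x^{2/3}$ times a universal function of $x/L_c$, where $L_c$ is the capillary length. The error is at most of order $x^{1/2}$, up to a logarithm at positive temperature, and we give numerical bounds on the prefactors. Two amplitudes are computed exactly: that of the rare large thermal fluctuations, and that of the mean pinning force at a distance from the line. These results hold for any strength of the disorder.

## 1 Introduction

The edge of a liquid that partially wets a heterogeneous solid is not straight. It bends to cover the favourable parts of the substrate, against a non-local capillary elasticity [1]. The pinning energy is an integral over the wetted area, so the disorder is of the random-field type.

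Scaling arguments distinguish three regimes. Below the Larkin length $\xi$ the disorder acts as a random force, and the wandering exponent is $1/2$ [2]. Above $\xi$ the Imry–Ma balance gives $1/3$ [1,3]. Above the capillary length $L_c$, gravity flattens the line. Motivated by experiments on helium [4], Hazareesing and Mézard [5] computed the whole correlation function with the Gaussian variational method [6]. The error of this method is not controlled for a one-component line.

Since then, the functional renormalisation group has given universal amplitudes as expansions around the upper critical dimension [7]. The droplet picture predicts that thermal fluctuations are dominated by rare large events [8].

The closest rigorous result is that of Dembin, Elboim and Peled [9]. For ground states in a finite box, with nearest-neighbour elasticity and a fractional Brownian potential, they obtain the height up to unspecified constant factors. The energy of the one-dimensional Brownian case is analysed in [10]. Wandering exponents are also known for a polymer with infinitely many components [11], and long-range elasticity has been treated for a disorder that is linear in the height [12]. For the contact line, we know of no published proof even of the exponent $1/3$.

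Our aim is to establish the asymptotic form of the correlation function itself, for the infinite line, at any temperature and with gravity. The method rests on one observation: seen from the line, the disorder has a density that is log-concave jointly in the disorder and in the elastic kernel. We combine this with the tilt symmetry [13] and with the argument by which Brascamp and Lieb proved Prékopa's theorem [14]. Log-concavity is known for the position of a single particle in a Brownian potential [15], and convexity of the disorder conditioned on a configuration has been used for spin glasses [16]. Here the joint convexity gives comparison inequalities that are uniform in the length of the line.

Section 2 defines the model and states the results. Section 3 collects the consequences of symmetry and scaling. Section 4 treats the correlation function, and section 5 the two exact amplitudes. Section 6 compares with the variational solution. Technical steps are in three appendices.

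## 2 The model

The substrate is periodic in $x$, with width $L$. The height $\Phi(x)$ is a real trigonometric polynomial with wave numbers $0<|k|\le\Lambda$. These polynomials form a space of dimension $n\le\Lambda L/\pi$, with scalar product $(\Phi,\Phi')=\int_0^L\Phi\Phi'\,dx$. The hamiltonian is

$$H=\tfrac12(\Phi,K\Phi)+V(\Phi),\qquad V(\Phi)=\int_0^Ldx\int_0^{\Phi(x)}dy\;e(x,y).\tag{1}$$

The kernel is $K(k)=c\sqrt{k^2+\mu^2}$, with $\mu=1/L_c\ge0$. The field $e$ is centred and Gaussian, with

$$\overline{e(x,y)e(x',y')}=\delta(x-x')\,C_0(y-y'),\qquad C_0(y)=\frac W{\Delta^2}\,C\Big(\frac y\Delta\Big).\tag{2}$$

We assume $C(0)=1$, $C''(0)=-1$, $\int(1+|r|)|C(r)|\,dr<\infty$ and $\int C>0$. The main example of [5] is $C(r)=e^{-r^2/2}$ with $\Lambda=2\pi/\Delta$. We set

$$\sigma=\int_{-\infty}^\infty C_0(y)\,dy,\qquad \xi=\frac{c^2\Delta^4}{W}.$$

Brackets denote the thermal average at temperature $T=1/\beta$, and $\mathbb E=\overline{\langle\,\cdot\,\rangle}$ is the full average. By $T=0$ we mean the limit $T\to0$ at fixed $L$. The correlation function is

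$$B(x)=\lim_{L\to\infty}\mathbb E\,(\Phi(x)-\Phi(0))^2 .\tag{3}$$

We shall prove the following three statements.

**(I) The correlation function.** The limit (3) exists for all $T\ge0$ and $L_c\le\infty$. There is a continuous function $\mathcal A$ on $[0,\infty)$, independent of $C$ and of all parameters, such that

$$B(x)=\Big(\frac{\sigma|x|}{c^2}\Big)^{2/3}\mathcal A\Big(\frac{|x|}{L_c}\Big)+O\big(\sqrt{r\ln r}\big),\qquad r=\min(|x|,L_c)\to\infty .\tag{4}$$

The implied constant does not depend on $x$ or $L_c$. At $T=0$ the error is, for all $x$ and $L_c$, at most

$$\Delta^2\sqrt{\frac{2|x|}{\xi}}\;\Big(2\alpha+\frac3{\sqrt{\pi\Lambda\xi}}\Big).\tag{5}$$

Here $\alpha$ depends only on $C$, and $\alpha^2=\sqrt2-1$ for $C(r)=e^{-r^2/2}$.

**(II) The prefactors.** As $u\to\infty$, $u^{2/3}\mathcal A(u)$ has a limit $2w$. Moreover

$$0<\mathcal A(0)\le\frac{3\Gamma(1/3)}{2\pi}\Big(\frac\pi4\Big)^{1/3}<1.19,\qquad \frac15\Big(\frac32\Big)^{2/3}\le w\le\frac34 .\tag{6}$$

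For large $L_c$, the root mean square width of the line is therefore between $0.51$ and $0.87$ times $(\sigma L_c/c^2)^{1/3}$.

**(III) Two exact amplitudes.** Let $T>0$ and $L_c=\infty$. Let $\psi=\Phi'-\Phi$ be the difference of two independent equilibrium lines on the same substrate. The laws of $\psi(x)$ are tight as $L\to\infty$, and every limit law satisfies

$$\mathbb P\big(|\psi(x)|>y\big)\sim\frac{3T}{\pi c\,y^2},\qquad y\to\infty .\tag{7}$$

If also $C(r)=o(r^{-2})$, then in the same limit the mean pinning force at a height $y$ above the line obeys

$$\mathbb E\,\frac1L\int_0^Le(x,\Phi(x)+y)\,dx\;\sim\;\frac{3\sigma}{2\pi c\,y^2},\qquad y\to+\infty .\tag{8}$$

The sign $\sim$ means that the ratio tends to one. The amplitude in (7) does not depend on the disorder, and the one in (8) does not depend on the temperature.

## 3 Symmetry and scaling arguments

We choose the units of height and energy so that $c=\sigma=1$. It is useful to allow any even, piecewise continuous kernel $K(k)\ge|k|$. We write $G=1/K$ for $|k|\le\Lambda$ and $G=0$ otherwise, and

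$$\|u\|^2=\int\frac{dk}{2\pi}\,u(k)^2,\qquad g=\int\frac{dk}{2\pi}\,G(k).$$

At finite $L$, the integrals over $k$ stand for $L^{-1}\sum_{k\ne0}$.

### 3.1 The tilt symmetry

The potential $V$ has stationary increments. Adding $-(h,\Phi)$ to $H$ therefore shifts the averaged law of $\Phi$ by $Gh$ [13]. Differentiating at $h=0$ gives, for any smooth non-random $u$ of polynomial growth,

$$\beta\,\overline{\langle\Phi\,u(\Phi)\rangle-\langle\Phi\rangle\langle u(\Phi)\rangle}=G\;\mathbb E\,\nabla u .\tag{9}$$

Take $u$ linear and use $\langle K\Phi+\nabla V\rangle=0$. This gives

$$\mathbb E\,\psi\otimes\psi=2TG,\qquad \mathbb E\,\Phi\otimes\Phi=TG+GMG,\qquad M=\overline{\langle\nabla V\rangle\otimes\langle\nabla V\rangle}.\tag{10}$$

The matrix $M$ is diagonal in $k$. With $N(k)=G(k)M(k)$,

$$B(x)=\int\frac{dk}{2\pi}\,2(1-\cos kx)\,G(k)\,[\,T+N(k)\,].\tag{11}$$

Let $\mathcal F=-T\,\overline{\ln\int e^{-\beta V}d\mathcal N}$, where $\mathcal N$ is the centred Gaussian measure of covariance $TG$, and let $\mathfrak f=\mathcal F/L$. The function $\mathcal F+\frac T2\ln\det K$ is concave in $K$. We can differentiate $\mathcal F$ either through the Boltzmann weight or through the heat equation for $\mathcal N$. The two computations give

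$$\delta\mathcal F=-\tfrac12\,{\rm Tr}\,(M\,\delta G),\qquad M=\mathbb E\,[\nabla V\otimes\nabla V-T\,\nabla^2V].\tag{12}$$

### 3.2 The scale transformation

Let $b(q)$ be the square root of the Fourier transform of $C_0$. With two independent white noises $\omega_1,\omega_2$ we may write

$$V(\Phi)=\frac1{\sqrt\pi}\int_0^L\!dx\int_0^\infty\!dq\;\frac{b(q)}q\Big[(\cos q\Phi(x)-1)\,\omega_1(x,q)+\sin q\Phi(x)\;\omega_2(x,q)\Big].\tag{13}$$

Define

$$D=D[b]=\int_0^\infty\frac{dq}\pi\,b^2,\qquad D_2=\int_0^\infty\frac{dq}\pi\,q^2b^2,\qquad |m|_*^2=\int_0^\infty\frac{dq}\pi\,\frac{m(q)^2}{q^2}.$$

In (13) we allow any bounded real $b$ with $D$ and $D_2$ finite. For the model (2), $D=W/\Delta^2$ and $D_2=D/\Delta^2$. In that case $b^2$ is Lipschitz and $b(0)=1$, so that $|b-1|_*$ is finite. We define $\alpha$ by $|b-1|_*=\alpha\sqrt W$. For the Gaussian correlator,
$$\alpha^2=\sqrt{2/\pi}\int_0^\infty(1-e^{-q^2/4})^2q^{-2}\,dq=\sqrt2-1 .$$

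Now divide lengths by $\ell$, heights by $\ell^{1/3}$ and energies by $\ell^{2/3}$. The parameters change as

$$(b,\Lambda,\mu,T)\;\longrightarrow\;(b_\ell,\;\ell\Lambda,\;\ell\mu,\;\ell^{-2/3}T),\qquad b_\ell(q)=b(\ell^{-1/3}q).\tag{14}$$

If $N'$ refers to the rescaled model, then $N(k)=\ell^{2/3}N'(\ell k)$. Also $D[b_\ell]=\ell^{1/3}D$ and $|b_\ell-1|_*=\ell^{-1/6}|b-1|_*$.

As $\ell\to\infty$ the parameters tend to $b=1$, $\Lambda=\infty$, $T=0$. The scaling arguments take for granted that $N$ has a finite, non-zero limit there. This is what we must prove.

## 4 The convexity computation

We first work at finite $L$ and $T>0$, with the integrals in (13) replaced by finite sums. Appendix A shows that the resulting inequalities pass to (13). It also shows that $\mathfrak f$ (for bounded $G$) and $M$ have limits as $L\to\infty$, which obey the same inequalities.

### 4.1 The disorder seen from the line

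A finite sum has the form $V(\Phi)=\omega\cdot(X(\Phi)-X(0))$, where $\omega$ is a standard Gaussian vector. Here $X(\Phi)=R_\Phi X(0)$, and $R_\Phi$ rotates each cosine–sine pair by the angle $q\Phi(x)$.

Introduce the variables $z=(\eta,f)$, with $\eta=R_{-\Phi}\,\omega$ and $f=K\Phi$. The Gibbs density at $\Phi$ equals $e^{-U}$, where

$$U(z,K)=\ln\int d\psi\;\exp\Big\{-\beta\big[\tfrac12(\psi,K\psi)+(f,\psi)+\eta\cdot(X(\psi)-X(0))\big]\Big\}.\tag{15}$$

The exponent is linear in $(\eta,f,K)$, so $U$ is *jointly convex* in these variables. The change from $(\omega,\Phi)$ to $z$ has Jacobian $\det K$. Under $\mathbb E$, the density of $z$ is therefore proportional to $e^{-\Psi}$, with

$$\Psi=U+\tfrac12|\eta|^2,\qquad \int e^{-\Psi}dz={\rm const}\times\det K .\tag{16}$$

The Hessian $\Psi_{zz}$ is positive definite. The Brascamp–Lieb inequality [14, Theorem 4.1] then states that
$${\rm Var}\,u\le\mathbb E\,(\nabla u,\Psi_{zz}^{-1}\nabla u)$$
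for every $C^1$ function $u(z)$ of finite variance.

Let the kernel vary along a line $K+a\dot K$, and put $\kappa^2={\rm Tr}\,(G\dot K)^2$. Consider an observable $J(z,a)$ and a function $\Gamma(z)$ such that, at $a=0$,

$$(dJ[v])^2\le\Gamma\;d^2\Psi[v,v]\tag{17}$$

for every direction $v$ in $(z,a)$ space. We claim that

$${\rm Var}\,J\le\mathbb E\,\Gamma,\qquad \Big|\frac d{da}\mathbb E\,J\Big|\le\kappa\,\sqrt{\mathbb E\,\Gamma}.\tag{18}$$

To see this, first differentiate (16) twice in $a$, and $\mathbb EJ$ once:

$$\mathbb E\,\Psi_{aa}-{\rm Var}\,\Psi_a=\kappa^2,\qquad \frac d{da}\mathbb EJ=\mathbb EJ_a-{\rm Cov}(J,\Psi_a).$$

For real $s$ take $u=s\Psi_a+J$ and $v=(-\Psi_{zz}^{-1}\nabla u,\,s)$. By (17),

$$-\Gamma\le d^2\Psi[v,v]+2\,dJ[v]=s^2\Psi_{aa}+2sJ_a-(\nabla u,\Psi_{zz}^{-1}\nabla u).$$

Averaging and applying the Brascamp–Lieb inequality to $u$, we get

$$s^2\kappa^2+2s\,\frac d{da}\mathbb EJ+\mathbb E\,\Gamma-{\rm Var}\,J\ge0 .$$

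This holds for all $s$, which proves (18).

When $J$ depends only on $\eta$ we may take $\Gamma=|\nabla_\eta J|^2$, because $d^2\Psi[v,v]\ge|v_\eta|^2$.

### 4.2 Changing the disorder or the elasticity

We apply (18) to three observables.

*The pinning force.* The quantity $J=(h,\nabla V(\Phi))$ is linear in $\eta$, with $\Gamma\le D\,(h,h)$. Its mean vanishes by the symmetry $\Phi\to-\Phi$. Hence

$$0\le M\le\mathbb E\,\nabla V\otimes\nabla V\le D .\tag{19}$$

*A change of the disorder.* Replace $b$ by $b+tm$. Then $\partial_t\mathcal F=\mathbb EJ$ with $J=\eta\cdot\partial_tX(0)$, and $\Gamma\le L|m|_*^2$. Therefore

$$|\partial_a\partial_t\mathcal F|\le\kappa\,\sqrt L\;|m|_* .$$

By (12), $\partial_a\mathcal F=\frac12\sum_k(\dot K/K)N$, while $\kappa^2=\sum_k(\dot K/K)^2$. We integrate over $t$ and optimise over $\dot K$, which gives our central inequality:

$$\|N_b-N_{b'}\|\le2\,|b-b'|_* .\tag{20}$$

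If we integrate instead along the path of kernels $K^{1-s}K'^s$, we get

$$|\partial_t\mathfrak f(K)-\partial_t\mathfrak f(K')|\le|m|_*\,\|\ln(K/K')\| .\tag{21}$$

*A change of the elasticity.* For $Q$ diagonal in $k$, take $J=(\nabla V,Q\nabla V)-T\,{\rm Tr}\,Q\nabla^2V$. It depends only on $\eta$, and $\mathbb EJ={\rm Tr}\,QM$ by (12).

The squared gradient of the first term is at most $4D|Q\nabla V|^2$. By (19) its mean is at most $4D^2\,{\rm Tr}\,Q^2$. The squared gradient of the second term is at most $T^2D_2({\rm Tr}\,Q)^2/L\le T^2D_2(\Lambda/\pi)\,{\rm Tr}\,Q^2$. Integrating (18) along the same path,

$$\|M_K-M_{K'}\|\le D_T\,\|\ln(K/K')\|,\qquad D_T=2D+T\sqrt{D_2\Lambda/\pi}.\tag{22}$$

### 4.3 Effect of the cut-off and of the temperature

Take two cut-offs $\Lambda<\Lambda'$. Let $G_<$ and $G_>$ be the parts of $1/K$ on $|k|\le\Lambda$ and on $\Lambda<|k|\le\Lambda'$. We interpolate with $G_<+sG_>$, $0<s\le1$.

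Let $\delta G$ be supported on $|k|\le\Lambda$, and let $\delta M$ be the variation of $M$ that it produces. The second derivative of $\mathcal F$ with respect to $G$ is symmetric, so (12) and (22) give

$$|\partial_s{\rm Tr}\,(M\,\delta G)|=|{\rm Tr}\,(G_>\,\delta M)|\le L\,D_T\,\|G_>\|\,\|\delta G/G_<\| .$$

The low modes of $N$ thus change by at most $D_T\|G_>\|$ in norm. By (19) the high modes have norm at most $D\|G_>\|$. Letting $T\to0$ and $L\to\infty$, with $\|G_>\|^2\le1/(\pi\Lambda)$, we obtain

$$\|N_{\Lambda'}-N_\Lambda\|\le\frac{3D}{\sqrt{\pi\Lambda}}\qquad(T=0).\tag{23}$$

The temperature is handled by taking $J=U$, whose thermal average is the entropy. The computation is in appendix B. For $L\to\infty$ it gives

$$\|N_T-N_{T=0}\|\le3T\sqrt{\Lambda/\pi}+4\sqrt{TDg}.\tag{24}$$

### 4.4 The universal correlation function

Set $T=0$ and $L=\infty$, and define

$$\varepsilon(b,\Lambda)=2\,|b-1|_*+\frac{3D[b]}{\sqrt{\pi\Lambda}} .$$

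By (20) and (23), two models with the same kernel satisfy $\|N-N'\|\le\varepsilon+\varepsilon'$. The transformation (14) multiplies $\varepsilon$ by $\ell^{-1/6}$, so $\varepsilon$ takes arbitrarily small values. By completeness, each kernel has a unique function $N_*\ge0$ such that

$$\|N-N_*\|\le\varepsilon(b,\Lambda)\quad\text{for all } b \text{ and }\Lambda.\tag{25}$$

For the kernels $K_\mu=\sqrt{k^2+\mu^2}$, uniqueness and (14) imply $N_*(k;\mu)=\ell^{2/3}N_*(\ell k;\ell\mu)$ for every $\ell$. In particular $N_*(k;0)=a_*|k|^{-2/3}$ for a constant $a_*\ge0$. It also follows that

$$\int\frac{dk}{2\pi}\,\frac{2(1-\cos kx)}{K_\mu(k)}\,N_*(k;\mu)=|x|^{2/3}\mathcal A(\mu|x|),\qquad \mathcal A(0)=\frac{3\Gamma(1/3)}{2\pi}\,a_* .\tag{26}$$

This defines $\mathcal A$. Now

$$\|2(1-\cos kx)/K_\mu\|^2\le\min(2|x|,\,8L_c).\tag{27}$$

By (11), (25) and the Cauchy–Schwarz inequality, $B(x)$ differs from (26) by at most $\varepsilon\min(2|x|,8L_c)^{1/2}$. Restoring the units gives (5), and (4) at $T=0$.

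### 4.5 Effect of gravity

Let $B^\circ_\mu$ be the part of (11) that contains $N$. Then

$$B^\circ_0-B^\circ_\mu=\int_{|k|\le\Lambda}\frac{dk}{2\pi}\,2(1-\cos kx)\Big[\frac{M_0-M_\mu}{k^2}+M_\mu\Big(\frac1{k^2}-\frac1{k^2+\mu^2}\Big)\Big].$$

We have $\|\ln(K_\mu/K_0)\|^2=\mu\ln2$ and $\|2(1-\cos kx)/k^2\|^2=2|x|^3/3$. Using (22) for the first term and (19) for the second,

$$|B^\circ_\mu(x)-B^\circ_0(x)|\le D_T\sqrt{\tfrac23\ln2}\;\mu^{1/2}|x|^{3/2}+\tfrac12D\mu x^2 .\tag{28}$$

In the same way, $B^\circ_\mu(1)$ is continuous in $\mu$ on $[0,\infty)$. The function $\mathcal A(\mu)$ is its uniform limit as $\varepsilon\to0$, so it is continuous too.

We can now prove (4) at $T>0$. The term $TG$ in (11) contributes $O(\ln r)$. It remains to compare $B^\circ$ at temperatures $T$ and $0$.

- If $L_c\le x^2$, then $g=\pi^{-1}{\rm arsinh}(\Lambda L_c)=O(\ln r)$. By (24) and (27), the difference is $O(\sqrt{r\ln r})$.
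- If $L_c>x^2$, we first replace $L_c$ by $x^2$ at both temperatures. By (28) this costs $O(|x|^{1/2})$, and the previous case applies.

This completes the proof of (I).

### 4.6 Bounds on the prefactors

Since $N_*$ is universal, we may estimate it with any convenient disorder. We take $b=1/(1+\delta^2q^2)$, for which $D=1/(4\delta)$ and $2|b-1|_*=\sqrt\delta$.

*Upper bounds.* Letting $\Lambda\to\infty$ in (19) and (25),

$$\Big\|\Big(N_*-\frac1{4\delta K}\Big)_+\Big\|^2\le\delta .\tag{29}$$

For $K=|k|$ the left side equals $4\delta a_*^3/\pi$. Hence $a_*^3\le\pi/4$, which is the upper bound on $\mathcal A(0)$.

For $K=K_1$ put $w=\int\frac{dk}{2\pi}N_*/K_1$. Since $\|1/K_1\|^2=1/2$, inequality (29) gives $w\le1/(8\delta)+\sqrt{\delta/2}$. This equals $3/4$ at $\delta=1/2$. The Riemann–Lebesgue lemma applied to (26) shows that $u^{2/3}\mathcal A(u)\to2w$.

*Lower bound on $w$.* A Gaussian integration by parts and (9) give $\overline{K\langle\Phi\rangle\otimes\omega}=-\mathbb E\,\nabla X$. We project $K\langle\Phi\rangle$ on the linear functions of $\omega$. Bessel's inequality then gives

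$$M(k)\ge\int_0^\infty\frac{dq}\pi\,b(q)^2\,\big|\mathbb E\,e^{iq\Phi(x)}\big|^2 .\tag{30}$$

Write $S=\mathbb E\,\Phi(x)^2$. Our $b$ is the characteristic function of a Laplace variable of variance $2\delta^2$. The right side of (30) is therefore $\int p^2$, where $p$ is a centred probability density of variance $v=S+2\delta^2$.

Apply the Cauchy–Schwarz inequality to $\int p(y)(5v-y^2)_+\,dy\ge4v$. This gives the classical bound $\int p^2\ge3/(5\sqrt{5v})$, and so

$$S\ge\frac{3\,\|G\|^2}{5\sqrt{5(S+2\delta^2)}} .$$

Take $K=K_1$ and let $T\to0$, $L\to\infty$, $\Lambda\to\infty$, $\delta\to0$, in this order. Then $S\to w$, and $w^{3/2}\ge3/(10\sqrt5)$. This is the bound in (6).

*Positivity of $a_*$.* Suppose that $a_*=0$. Let $K'$ equal $K_0$ for $|k|\le k_0$ and $K_1$ for $|k|>k_0$. At $T=0$, concavity of $\mathcal F$ in $K$ gives

$$\int dk\,(K'-K_0)\,\frac{N[K']}{K'}\le\int dk\,(K'-K_0)\,\frac{N[K_0]}{K_0}.$$

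Both weights are square integrable, so the inequality passes to $N_*$. Hence $N_*[K']=0$ on $|k|>k_0$.

Fix any $(b,\Lambda)$. By (25), $N[K']$ has norm at most $\varepsilon$ on $|k|>k_0$. As $k_0\to0$, (22) shows that $M[K']\to M[K_1]$. Thus $\|N[K_1]\|\le\varepsilon$ and $\|N_*[K_1]\|\le2\varepsilon$. Since $\varepsilon$ can be arbitrarily small, this contradicts $w>0$, and (II) is proved.

## 5 The rare thermal fluctuations

By (10), $\frac\beta2\mathbb E\,\psi(x)^2=g$. Each unit of the logarithm of the length contributes $1/\pi$ to $g$. Lengths scale as heights cubed, so each unit of $\ln|\psi|$ should contribute $3/\pi$, and this is the content of (7). We now turn this counting into a proof.

### 5.1 The response to a change of disorder

Define

$$\Theta(q)=\frac\beta{q^2}\,\mathbb E\,\big(1-\cos q\psi(x)\big).$$

Let $m$ be bounded with compact support in $(0,\infty)$, and suppose that $b$ stays away from zero on this support. Perturb $b$ into $b+tm/b$. A Gaussian integration by parts gives

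$$-\partial_t\mathfrak f\,\big|_{t=0}=\theta,\qquad \theta=\int_0^\infty\frac{dq}\pi\,m(q)\,\Theta(q).\tag{31}$$

We need two further estimates. The first is proved in appendix B:

$$0\le-\partial_t^2\mathfrak f\le D[m/b]\;g .\tag{32}$$

For the second, apply (9) to $u=\Phi(x)^3$ and use $(\Phi'-\Phi)(\Phi'^3-\Phi^3)\ge\psi^4/4$. This gives $\beta\,\mathbb E\,\psi(x)^4\le24\,gS$, and therefore

$$0\le g-\Theta(q)\le q^2gS .\tag{33}$$

### 5.2 The distance between two replicas

Choose a sequence $L\to\infty$ along which the law of $|\psi(x)|$, without gravity, converges on $[0,\infty]$. From now on $\Theta$ refers to this limit law. A possible atom at infinity contributes with the cosine replaced by zero, by the Riemann–Lebesgue lemma.

Rescale the model by (14), and give the rescaled model the kernel $K_\nu$. Call $\theta_\ell(\nu)$ the limit of (31) as $L\to\infty$. For $\nu>0$ it exists because $\mathfrak f$ converges and obeys (32). For $\nu=0$,

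$$\theta_\ell(0)=\int_0^\infty\frac{dq}\pi\,m(q)\,\Theta(\ell^{-1/3}q).$$

We compare the scales $\ell$ and $\ell'=\lambda^3\ell$, with $\lambda$ fixed and $\ell\to\infty$. Put $\nu_+=(\ln\ell)^3$ and $\nu_-=1/\nu_+$. For $\nu\ge\nu_-$ we have
$$g=\pi^{-1}{\rm arsinh}(\ell\Lambda/\nu)=O(\ln\ell).$$
Under (14), the right sides of (23), (24) and (25) are then all $O(\ell^{-1/6}\sqrt{\ln\ell})$.

*Weak gravity.* By (21),

$$\theta_\ell(\nu)-\theta_\ell(0)=O(\sqrt\nu)\tag{34}$$

uniformly for large $\ell$. Taking $\nu=1$ and using (33), we get $\theta_\ell(0)=O(\ln\ell)$. For $m\ge0$, an atom at infinity would make $\theta_\ell(0)$ grow like $\ell^{2/3}$. There is therefore no such atom, which proves tightness.

*Strong gravity.* At $\nu=\nu_+$, inequalities (24) and (25) give $S=O((\ln\ell)^{-2})$, since the main term is $w\nu_+^{-2/3}$. So $gS\to0$, and (33) gives

$$\theta_{\ell'}(\nu_+)-\theta_\ell(\nu_+)\longrightarrow\frac{3\ln\lambda}\pi\int_0^\infty\frac{dq}\pi\,m .\tag{35}$$

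*Intermediate gravity.* For the disorder $b_\ell+tm/b_\ell$, with $|t|\le1$, define

$$E_\ell(t)=\mathfrak f(K_{\nu_+})-\mathfrak f(K_{\nu_-})=\frac12\int_{\nu_-}^{\nu_+}d\nu\int\frac{dk}{2\pi}\,(\partial_\nu\ln K_\nu)\,N .$$

We compare the functions $N$ at the scales $\ell$ and $\ell'$. We use (24) to reach $T=0$, then (23) to equalise the cut-offs, and then (20) to equalise the disorders. The total difference is $O(\ell^{-1/6}\sqrt{\ln\ell})$ in norm. Since $\|\partial_\nu\ln K_\nu\|=1/(2\sqrt\nu)$, it follows that

$$\sup_{|t|\le1}|E_\ell-E_{\ell'}|=O\big(\ell^{-1/6}(\ln\ell)^2\big).$$

By (32), the second derivative of $E_\ell-E_{\ell'}$ is $O(\ln\ell)$. Taylor's formula with step $\ell^{-1/12}$ shows that its first derivative at $t=0$ tends to zero. In other words,

$$[\theta_{\ell'}(\nu_+)-\theta_{\ell'}(\nu_-)]-[\theta_\ell(\nu_+)-\theta_\ell(\nu_-)]\longrightarrow0 .\tag{36}$$

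Combine (34) at $\nu_-$ with (35) and (36), and write $Y=\ell^{1/3}$. We obtain

$$\lim_{Y\to\infty}\int_0^\infty dq\;m(q)\Big[\Theta\Big(\frac q{\lambda Y}\Big)-\Theta\Big(\frac qY\Big)\Big]=\frac{3\ln\lambda}\pi\int_0^\infty dq\;m(q).\tag{37}$$

This holds for all $m$ and $\lambda$. A Tauberian argument, given in appendix C, converts it into (7).

### 5.3 The pinning force near the line

By a Gaussian integration by parts, the left side of (8) equals $\beta\,\mathbb E\int_0^{\psi(x)}C_0(y-u)\,du$. The law of $\psi$ is symmetric, so in the limit $L\to\infty$ this becomes

$$\int_0^\infty du\;p(u)\,[\,C_0(y-u)-C_0(y+u)\,],\qquad p(u)=\frac\beta2\,\mathbb P(|\psi(x)|>u).$$

By (7), $p$ is integrable and $u^2p(u)\to3/(2\pi c)$. The second term, and the part $u<y/2$ of the first, are $o(y^{-2})$ because $C(r)=o(r^{-2})$. On $u>y/2$, dominated convergence gives $3\sigma/(2\pi cy^2)$ to leading order. This proves (8) and completes (III).

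## 6 Comparison with the variational solution

### 6.1 The correlation function

For $C(r)=e^{-r^2/2}$ and no gravity, (4) reads

$$\sqrt{B(x)}\sim(2\pi)^{1/6}\sqrt{\mathcal A(0)}\;\Delta\,|x/\xi|^{1/3}.$$

By (6) the prefactor is less than $1.48$. Reference [5] quotes $1.14$, while the large-distance limit of its integral formula (31) is $[2\pi^{1/3}\Gamma(1/3)/3^{3/2}]^{1/2}\simeq1.23$. Both values respect the bound.

The Larkin regime can also be checked. At $T=0$ and $\mu>0$, (19) gives $S\le D/(2\mu)$. Then (30) gives
$$M_\mu\ge D-D_2S\ge D\,\Big(1-\frac1{2\mu\xi}\Big).$$
We transfer this bound to $\mu=0$ as in the first term of (28), and choose $\mu=|x|^{-1/3}\xi^{-2/3}$. Without gravity and for $\Lambda\to\infty$, this yields

$$1-2\,|x/\xi|^{1/3}\le\frac{B(x)}{\Delta^2|x|/\xi}\le1 .$$

The short-distance prefactor of [5] is thus exact.

### 6.2 The correction due to gravity

At $T=0$, inequality (28) reads

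$$|B_\mu(x)-B_0(x)|\le\Delta^2\,\frac{|x|}\xi\Big[\,1.36\sqrt{\frac{|x|}{L_c}}+\frac{|x|}{2L_c}\Big].$$

At fixed $x/\xi$, the correction is therefore $O((\xi/L_c)^{1/2})$. This rules out the correction of order $(\xi/L_c)^{1/3}$ found in section 4.5 of the arXiv version of [5].

The likely origin of the difference is the value at $u=0$ of the Parisi self-energy. It vanishes without gravity. With gravity it is of order $(\xi/L_c)^{1/3}$, but it does not appear in the correlation function given there.

### 6.3 Replica symmetry breaking

In the variational solution, $\psi(x)$ is a mixture of Gaussians labelled by a uniform variable $u\in[0,1]$. At small $u$ their variance is $3T/(\pi cu)-\Delta^2$ [5, appendix A]. The tail of this mixture is $3T/(\pi cy^2)$. By (7), the broken-symmetry solution is asymptotically exact for this observable, amplitude included, although the line has a single component.

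## 7 Discussion and perspectives

At large distances, the correlation function of the equilibrium contact line depends on the substrate through the single number $\sigma$. The shape of the correlator, the cut-off and the temperature contribute at most a relative correction of order $r^{-1/6}$, up to a logarithm.

Some questions remain open. We have not computed $\mathcal A(0)$, and our proof that it is positive gives no useful numerical lower bound. We have not shown that the error term in (4) is optimal. The method also needs Gaussian disorder and harmonic elasticity.

Finally, all our statements concern equilibrium. The advancing line of the experiments [4] may be closer to depinning, where a different exponent is expected [7]. Equation (8) offers a possible test of equilibration. It has no adjustable parameter once the substrate has been mapped, and unlike (7) its amplitude is not small at low temperature.

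## Appendix A. Finite sums and the limit of an infinite line

**Finite sums.** In (13), replace the $x$ integral by a Riemann sum. Cut a large compact $q$ interval into small cells. In each cell replace $b/q$ by its mean, and replace $q$ inside the sine and cosine by the left end point. This operation is linear in $b$. By Jensen's inequality it does not increase $D$, $D_2$ or $|\cdot|_*$. On a finite-dimensional space of piecewise continuous functions the $x$ sums converge to the integrals, so the constants used in the text are correct in the limit.

For a finite sum, $X$ is bounded. The Gibbs density is then within a factor $e^{O(|\eta|)}$ of a Gaussian density. Thus $e^{-\Psi}$ has Gaussian decay and the derivatives of $U$ grow at most exponentially. This justifies the differentiations of section 4.1.

Let $\gamma(\psi)$ be the variance of $V(\Phi+\psi)-V(\Phi)$, and let $\gamma_j$ be the same quantity for the $j$-th approximation. The $\gamma_j$ converge to $\gamma$ locally uniformly, and they are $o(|\psi|^2)$ at infinity, uniformly in $j$. Hence $|\gamma_j-\gamma|\le o(1)(1+|\psi|^2)$. Gaussian interpolation and (10) give

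$$|\mathcal F_j-\mathcal F|\le\tfrac\beta4\,o(1)\,(1+2T\,{\rm Tr}\,G)\longrightarrow0 .$$

The first derivatives in $K$ and in $t$ then converge by concavity. In integrated form, our inequalities for $M$, $N$ and $\mathfrak f$ involve only these first derivatives, so they hold for (13).

**The limit $L\to\infty$.** The definition of $\mathcal F$ makes sense for any positive finite-rank operator $G$ whose range consists of piecewise continuous functions. Neither (12) nor (19) uses translation invariance. They give

$$|\mathcal F(G)-\mathcal F(G')|\le\tfrac D2\,{\rm Tr}\,|G-G'|.\tag{38}$$

Suppose first that $\sqrt{G(k)}$ is smooth with compact support. Let $G_L$ be the corresponding operator for width $L$. Let $G'$ be the direct sum of $\lfloor L/l\rfloor$ copies of $G_l$ on disjoint intervals, so that $\mathcal F(G')=\lfloor L/l\rfloor\,\mathcal F(G_l)$.

The real-space kernel of $\sqrt G$ decays rapidly. The squared Hilbert–Schmidt norm of $\sqrt{G_L}-\sqrt{G'}$ is therefore $O(L/l+l)$, including the missing zero modes. Each of the two square roots has squared norm $O(L)$. By the Cauchy–Schwarz inequality and (38),

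$$\limsup_{L\to\infty}\;|\mathfrak f_L-\mathfrak f_l|=O(l^{-1/2}).$$

So $\mathfrak f_L$ converges. By (38) again, this extends to every bounded, piecewise continuous $G$ with compact support.

Now let $K$ be bounded away from zero, and let $\delta G$ be piecewise continuous on $|k|\le\Lambda$. By (22), the derivative of $\mathfrak f_L$ in the direction $\delta G$ is Lipschitz, uniformly in $L$. It therefore converges too. By (12), this means that $M(k)$ converges weakly.

For a general $K\ge|k|$, compare with $\max(K,\nu)$. By (22), this changes $M$ by at most $D_T\sqrt{2\nu/\pi}$ for all $L$, so weak convergence follows again. The case $T=0$ is obtained in the same way, since the bound (39) below is uniform in $L$ when $K$ is bounded away from zero.

In particular the limit (3) exists. Our inequalities survive because norms are weakly lower semicontinuous.

## Appendix B. Two thermal estimates

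**Proof of (24).** The mean entropy of the Gibbs measure is $\mathbb E\,U$. The Maxwell relation reads

$$\tfrac12\,\partial_T\,\mathbb E\,(\Phi,\dot K\Phi)=-\frac d{da}\mathbb E\,U .$$

We apply (18) to $J=U$, so we must find a suitable $\Gamma$.

Fix $\omega$, and write $\Phi'=\Phi+\psi$ in (15). Up to a constant, a direction $v$ changes the square bracket there by a function

$$Z(\Phi')=Z_0(\Phi')+u\cdot X(\Phi'),\qquad |u|=|v_\eta| .$$

Here $Z_0$ belongs to the span $\mathcal P$ of the linear functions and of $(\Phi',\dot K\Phi')$. This space has dimension $n+1$ and does not depend on $\Phi$. Writing ${\rm var}$ for the thermal variance,

$$dU[v]=\beta\,(Z(\Phi)-\langle Z\rangle),\qquad d^2\Psi[v,v]=\beta^2\,{\rm var}\,Z+|u|^2 .$$

Choose a basis of pairs $(Z_{0,i},u_i)$ that is orthonormal for this last quadratic form, with $u_i=0$ for the first $n+1$ of them. Then (17) holds with $\Gamma=\beta^2\sum_i(Z_i(\Phi)-\langle Z_i\rangle)^2$, and $\langle\Gamma\rangle=\beta^2\sum_i{\rm var}\,Z_i$.

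The first $n+1$ terms contribute $n+1$. Each remaining $Z_i$ is thermally uncorrelated with $\mathcal P$, so that ${\rm var}\,Z_i\le{\rm var}\,(u_i\cdot X)$. Orthonormality also implies $\sum_iu_i\otimes u_i\le1$. Therefore

$$\langle\Gamma\rangle\le n+1+\tfrac{\beta^2}2\,\langle|X(\Phi')-X(\Phi)|^2\rangle\le n+1+\tfrac{\beta^2}2D\,\langle|\psi|^2\rangle .$$

By (10), $\mathbb E\,\Gamma\le n+1+\beta DLg$.

We now integrate (18) over the temperature and optimise over $\dot K$. The integral converges at zero, so the limit $T\to0$ exists. Subtracting the thermal term in (10) costs a further $T\sqrt{n/L}$. Altogether,

$$\|N_T-N_{T=0}\|\le3T\sqrt{(n+1)/L}+4\sqrt{TDg}.\tag{39}$$

**Proof of (32).** Put $h=\partial_tX(0)$. Then

$$-\partial_t^2\mathcal F=\tfrac\beta2\,\mathbb E\,I^2,\qquad I=\partial_tV(\Phi')-\partial_tV(\Phi)=\eta\cdot(R_\psi h-h).$$

Condition the two-replica measure on $\psi$. The density of $z$ is then proportional to $\exp(-2U-\frac12|\eta|^2)$, times the exponential of a linear function. By the Brascamp–Lieb inequality, the conditional variance of $I$ is at most $|R_\psi h-h|^2\le D[m/b]\,|\psi|^2$.

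The conditional mean of $I$ vanishes. Indeed, change the sign of $\omega_2$ and send $(\Phi,\Phi')$ to $(-\Phi',-\Phi)$. This preserves the joint law and $\psi$, and it reverses $I$. Since $\mathbb E\,|\psi|^2=2TLg$, inequality (32) follows.

## Appendix C. The Tauberian step

Let $\tau(dy)=\frac\beta2\,y^2\,\mathbb P(|\psi(x)|\in dy)$, and let $\tau_Y$ be its image under $y\mapsto y/Y$. Put $\varphi(u)=2(1-\cos u)/u^2$, so that $\Theta(q/Y)=\int\varphi(qy)\,\tau_Y(dy)$. By Frullani's integral, (37) can be written

$$\int h\,d\tau_Y\longrightarrow\frac3\pi\int_0^\infty h(y)\,\frac{dy}y,\qquad h(y)=\int dq\;m(q)\,[\varphi(qy/\lambda)-\varphi(qy)].\tag{40}$$

Each $h$ is continuous and $O(\min(y^2,y^{-2}))$.

Take $\lambda=2$ and let $m$ be the indicator of $[1,2]$. Then $h>0$, because $\varphi(u/2)-\varphi(u)=\varphi(u/2)\sin^2(u/4)$. It follows that $\tau([Y,2Y])$ is bounded in $Y$. Every sequence $Y\to\infty$ thus has a subsequence along which $\tau_Y$ converges vaguely on $(0,\infty)$. The limit $\tau_\infty$ is also bounded on dyadic intervals, and the decay of $h$ allows us to pass to the limit in (40).

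The measure $\rho=\tau_\infty-\frac3\pi\frac{dy}y$ therefore annihilates every $h$. In the variable $\ln y$, the functions $h$ form a translation-invariant family. Their Fourier transforms are

$$\int_0^\infty h(y)\,y^{s-1}dy=2\,(\lambda^s-1)\,\Gamma(s-2)\cos\frac{\pi s}2\;\int m(q)\,q^{-s}dq,\qquad s\in i\mathbb R,$$

with the value $\ln\lambda\int m$ at $s=0$. They have no common zero. By Wiener's theorem [17], such a family spans a dense subspace of $L^1$.

The convolution of $\rho$ with a continuous function of compact support is bounded, and it annihilates this family. It is therefore zero, and so $\rho=0$.

Hence $\tau_Y\to\frac3\pi\frac{dy}y$. Using the dyadic bound once more,

$$Y^2\,\mathbb P(|\psi(x)|>Y)=2T\int_{y>1}\frac{\tau_Y(dy)}{y^2}\longrightarrow\frac{3T}\pi .$$

Restoring $c$ gives (7).
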